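\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\def\R{\mathbb R}\def\C{\mathbb C}\def\Z{\mathbb Z}\def\F{\mathbb F}
\def\IS{\mathbb S}\def\IP{\mathbb P}\def\E{\mathbb E}
\def\M{\mathcal M}\def\A{\mathcal A}\def\Oh{\mathcal O}
\def\Hd{\mathcal H_{\boldsymbol d}[m]}
\def\tr{^{\rm t}}
\def\Re{\operatorname{Re}}\def\Im{\operatorname{Im}}
\def\cost{\operatorname{cost}}\def\vol{\operatorname{vol}}
\def\Jac{\operatorname{Jac}}\def\rank{\operatorname{rank}}

\title{\bf The Homology of Real Projective Sets at Cost $D^{\Oh(n)}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{quote}\small
{\bf Abstract.}
We give a deterministic algorithm for the integer homology groups of a real
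projective set defined by a well-posed system of equations of degree at most
$D$ in $n+1$ variables. Its expected cost on random systems is $D^{\Oh(n)}$,
and it needs to know its input only to a precision polynomial in $D$ and the
condition number. The corresponding bound of Cucker, Krick and Shub is
$(nD)^{\Oh(n^3)}$, and holds only outside an exceptional set. A second
algorithm computes the Betti numbers modulo~2 with cost $D^{\Oh(n)}$ on every
input, singular or not.
{\bf AMS classification numbers:} 65Y20, 14P25, 14Q20.
\end{quote}

\section{Introduction}

This paper is about the exponent in the cost of computing the homology of a
real projective set.

For equations of degree at most $D$ in $n+1$ variables the natural target is
$D^{\Oh(n)}$. This is the order of the Oleinik--Petrovsky--Thom--Milnor bound
on the Betti numbers, and of the cost of deciding emptiness or computing the
Euler characteristic~\cite{BPR}. For $D\ge n^2$ the input alone has at least
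$D^{n/2}$ coefficients. In that range the target is polynomial time, and no
algorithm that reads its input can have an exponent sublinear in~$n$.

The published symbolic algorithms do not reach this target. Cylindrical
decomposition gives all homology groups with cost $D^{2^{\Oh(n)}}$, and the
first $\ell$ of them can be had with cost $D^{n^{\Oh(\ell)}}$
(see~\cite{BPR,BK}). Even for the number of connected components, the bounds
are $(n^{\log n}D)^{\Oh(n\log^2n)}$, due to Basu and Roy~\cite{BR}, and
$(nD)^{\Oh(n\log n)}$ for the randomized algorithm of Safey El Din and
Schost~\cite{SS} on smooth bounded sets.

A numerical approach was opened by Cucker, Krick and Shub~\cite{CKS}. Their
algorithm has cost $(nD\kappa(f))^{\Oh(n^2)}$, where $\kappa(f)$ is a
condition number of the input system $f$. For a random $f$ with $N$
coefficients this is $(nD)^{\Oh(n^3)}$ with probability $1-(nD)^{-n}$, and
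$2^{\Oh(N^2)}$ with probability $1-2^{-N}$. The method was carried over to
semialgebraic sets in~\cite{BCL,BCT}, and sharpened in~\cite{CET} by means of
the supremum norm. In these bounds the condition number is raised to a power
of order $n^2$. Since its tail estimate decays only like $1/t$, they say
nothing about the expected cost. An adaptive grid was proposed in~\cite{Han}.

We reach the target in two senses: on the average for homology over $\Z$, and
in the worst case for homology over $\F_2$.
\medskip

We use the notation of~\cite{CKS}. Let $1\le m\le n$ and let $\Hd$ be the
space of systems $f=(f_1,\dots,f_m)$ of real forms in $X_0,\dots,X_n$ of
degrees $d_1,\dots,d_m\ge2$. Put $D:=\max d_i$ and $N:=\dim\Hd$. The zero sets
of $f$ in the sphere $\IS^n$ and in $\IP^n(\R)$ are $\M_\IS$ and $\M_\IP$, and
$\IS^{N-1}$ is the unit sphere of $\Hd$ for the Weyl norm. This norm and
$\kappa(f)$ are recalled in~\S\ref{ss:cond}. Cost is the number of arithmetic
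operations and comparisons. Implied constants never depend on $n$, $m$, the
degrees or~$f$.

\begin{theorem}\label{thm:main}
There is a deterministic algorithm that computes the Betti numbers and torsion
coefficients of $\M_\IS$ and $\M_\IP$ for every $f\in\Hd$ with
$\kappa(f)<\infty$, and satisfies the following.
\begin{description}
\item[(i)] $\cost(f)\le D^{\Oh(n)}(1+\kappa(f))^{4(n-m)+1}$.
\item[(ii)] For $f$ uniformly distributed in $\IS^{N-1}$,
$$\E\,\cost(f)\le D^{\Oh(n)}.$$
\item[(iii)] In particular, $\cost(f)\le(nD)^{\Oh(n)}$ with probability at
least $1-(nD)^{-n}$, and $\cost(f)\le2^{\Oh(N)}$ with probability at least
$1-2^{-N}$.
\item[(iv)] The algorithm has a variable-precision version for
$f\in\IS^{N-1}$. Its finest precision is $(D(1+\kappa(f)))^{-\Oh(1)}$, and its
number of bit operations satisfies {\rm(i)--(iii)}.
\end{description}
\end{theorem}

\begin{theorem}\label{thm:mod2}
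There is a deterministic algorithm that, for every $f\in\Hd$, computes the
dimensions of $H_j(\M_\IS;\F_2)$ and $H_j(\M_\IP;\F_2)$ for all $j$ with cost
$D^{\Oh(n)}$. In particular it counts connected components within this cost.
For integer coefficients of bit size $\tau$ it uses $\tau^{\Oh(1)}D^{\Oh(n)}$
bit operations.
\end{theorem}

Part~(i) of Theorem~\ref{thm:main} is proved in Section~\ref{sec:homology},
parts~(ii) and~(iii) in Section~\ref{sec:random}, and part~(iv) in
Section~\ref{sec:precision}. Theorem~\ref{thm:mod2} is proved in
Section~\ref{sec:mod2}.

\begin{remark}
One would like a single statement: integer homology with cost $D^{\Oh(n)}$ on
every input. We do not prove this. The proof of Theorem~\ref{thm:mod2} goes
through Smith theory for complex conjugation, and it gives neither the
rational Betti numbers nor the odd torsion.
\end{remark}

The first algorithm subdivides a cube adaptively and selects two nested unions
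of small cubes (Section~\ref{sec:pair}). Neither need have the right homology,
but the pair determines it. This use of a pair comes from persistent
homology~\cite{ChaLi,CEH}. Bounding a subdivision by an integral is the
continuous amortization of~\cite{BKY}, and the scaling by the supremum norm
follows~\cite{CET}. The main difficulty is that the Smith form of a complex
with $S$ cells costs about $S^{3.38}$, so that a bound on $\E\,S$ does not
suffice. We bound $\E\,S^p$ for every $p<7/2$. To do so we combine H\"older's
inequality with a deterministic bound on the total curvature of $\M_\IS$,
which reduces the $p$th moment to a computation at a single point.

The second algorithm follows Lefschetz thimbles along a path of complex
polynomials. The topology of thimbles is classical~\cite{Pham}, and their
encoding by opposite flags comes from the theory of Stokes
structures~\cite{HS}. Complex monodromy has been applied to real sets
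in~\cite{MP,Vas}, and made effective for complex hypersurfaces in~\cite{LPV}.

Section~\ref{sec:tools} collects the tools. The proofs of the estimates stated
there are postponed to Section~\ref{sec:proofs}.

\section{The ingredients}\label{sec:tools}

Throughout, $k:=n+1$, $r:=n-m$ and $\M:=\M_\IS$. The letter $C$ stands for
positive constants, not always the same.

\subsection{Condition and integrated condition}\label{ss:cond}

The Weyl norm of $f$, with $f_i=\sum_af_{i,a}X^a$, is given by
$\|f\|^2=\sum_{i,a}\binom{d_i}{a}^{-1}f_{i,a}^2$. We also use
$\|f\|_\infty:=\max_{x\in\IS^n}\|f(x)\|$, which is at most $\|f\|$. Vectors
carry the Euclidean norm and matrices the spectral norm. Let $\sigma_m$ denote
the $m$th singular value and let $\Delta:=\operatorname{diag}(\sqrt{d_i})$.
The condition number of~\cite{CKS} is
$$
\kappa(f):=\max_{x\in\IS^n}
\frac{\|f\|}{\big(\|f(x)\|^2+\sigma_m(\Delta^{-1}Df(x))^2\big)^{1/2}}.
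$$
Except in Section~\ref{sec:mod2} we assume that it is finite. Then $\M$ is
empty or a compact manifold of dimension $r$, and
\begin{equation}\label{eq:sigma}
\sigma(x):=\sigma_m(Df(x))\ge\|f\|_\infty/\kappa(f)\qquad\text{for }x\in\M.
\end{equation}
It is shown in~\cite[\S5]{CKS} that, for $f$ uniform in $\IS^{N-1}$, the
probability that $\kappa(f)\ge t$ is at most $(nD)^{\Oh(n)}/t$. So for each
fixed $c\ge1$,
\begin{equation}\label{eq:logkappa}
\E\log^c(2+\kappa(f))\le(n\log(nD))^{\Oh(1)}.
\end{equation}

The cost of our algorithm is governed by the {\em integrated condition number}
$$
\Lambda(f):=n^{r/2}\int_{\M}\Big(\frac{\|f\|_\infty}{\sigma(x)}\Big)^r dx .
$$
Here $dx$ is $r$-dimensional volume, which is counting measure when $r=0$.
Both $\kappa$ and $\Lambda$ are invariant under scaling of~$f$.

\subsection{Exact subroutines}

We use the following standard results; see~\cite{Ren}
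and~\cite[Chs.~11--14]{BPR}.

\begin{theorem}\label{thm:exact}
Let $s$ real polynomials of degree at most $e$ in $\nu$ variables be given,
with $e\ge2$.
\begin{description}
\item[(i)] With cost $(se)^{\Oh(\nu)}$ one can decide whether a Boolean
combination of sign conditions on them has a real solution. If the solutions
are finitely many, one can also list them by real univariate representations
of degree $e^{\Oh(\nu)}$.
\item[(ii)] If $\nu$ is bounded, one can compute a cylindrical decomposition
with sample points, eliminate quantifiers and find connected components with
cost $(se)^{\Oh(1)}$.
\end{description}
For integer coefficients of bit size $\tau$, the same bounds multiplied by
$\tau^{\Oh(1)}$ hold for the number of bit operations.
\end{theorem}

The next statement is Storjohann's bound~\cite{Sto}, used with fast integer
multiplication and the matrix multiplication exponent $2.38$ of~\cite{CW}.

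\begin{theorem}\label{thm:smith}
The Smith normal form of an integer matrix with bounded entries and at most
$S$ rows and columns can be computed deterministically with
$S^{3.38}(\log S)^{\Oh(1)}$ bit operations.
\end{theorem}

\subsection{Local geometry}

\begin{lemma}\label{lem:bernstein}
Let $f\in\Hd$ and $y,z\in\IS^n$. Then
$$
\|Df(y)\|\le2D\|f\|_\infty,\qquad
\|Df(y)-Df(z)\|\le4D^2\|f\|_\infty\|y-z\|.
$$
If $f(y)=0$, then also $\|f(z)-Df(y)z\|\le2D^2\|f\|_\infty\|z-y\|^2$.
\end{lemma}

Call $f$ {\em normalized} if $\frac1{8D^2}\le\|f\|_\infty\le\frac1{4D^2}$. In
that case $\sigma$ is $1$-Lipschitz on $\IS^n$ and $\sigma\le\frac14$. The
first part of the next lemma is a local form of Federer's criterion for the
reach~\cite{Fed}.

\begin{lemma}\label{lem:local}
Let $f$ be normalized and $y\in\M$.
\begin{description}
\item[(i)] If $y$ is a point of $\M$ nearest to $x\in\R^k$ and
$\|x-y\|<\sigma(y)/2$, then it is the only one.
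\item[(ii)] The integral of $\sigma^{-r}$ over
$\{z\in\M\mid\|z-y\|\le\sigma(y)\}$ is at least $2^{-r}n^{-r/2}$.
\end{description}
\end{lemma}

\subsection{Total curvature}

For $x\in\M$ let $v\in\R^m$ be a unit vector with $\|Df(x)\tr v\|=\sigma(x)$,
chosen as a measurable function of the matrix $Df(x)$. Let $H(x)$ be the
restriction of the quadratic form $\sum_iv_iD^2f_i(x)$ to $T_x\M$, seen as a
symmetric $r\times r$ matrix. Put
$$
J(x):=\det\big(I+H(x)^2/\sigma(x)^2\big)^{1/2}\ \ge1 .
$$
The next bound is obtained by the method of Chern and Lashof~\cite{CheLa}.

\begin{proposition}\label{prop:curv}
We have $n^{r/2}\int_\M J(x)\,dx\le D^{\Oh(n)}$.
\end{proposition}

Since $J\ge1$, this and~\eqref{eq:sigma} give
\begin{equation}\label{eq:Lambda}
\Lambda(f)\le D^{\Oh(n)}\kappa(f)^r.
\end{equation}

\subsection{Random matrices}

For an $m\times n$ matrix $B$ let $\Jac B:=\det(BB\tr)^{1/2}$. A GOE matrix is
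a symmetric matrix whose entries on and above the diagonal are independent
centered Gaussians, of variance $2$ on the diagonal and $1$ above it. Negative
moments like the one in~(ii) below were studied in~\cite{FK}.

\begin{lemma}\label{lem:matrices}
Fix $q\in(2,3)$ and put $a:=2q-3$. Constants may depend on~$q$.
\begin{description}
\item[(i)] If $a<2$, $s\in\{r,r+a\}$ and $B$ is a standard Gaussian
$m\times n$ matrix, then
$$\E\big[\Jac B\cdot\sigma_m(B)^{-s}\big]\le C^nn^{-r/2}\,\E\Jac B.$$
\item[(ii)] If $G$ is an $r\times r$ GOE matrix and $t>0$, then
$$\E\det(t^2I+G^2)^{-q/2}\le C^nn^{-qr/2}(1+t^{-a}).$$
\end{description}
\end{lemma}

\section{Computing a nested pair of cubical sets}\label{sec:pair}

We first normalize $f$. By repeated use of the first bound in
Lemma~\ref{lem:bernstein}, the ratio of $\|f\|_\infty$ to the largest absolute
value of a coefficient lies between $(2D)^{-D}$ and $N$. So a suitable scalar
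is found by successive doubling, with $D^{\Oh(n)}$ tests of the form
``is $\|f(x)\|\ge t$ for some $x\in\IS^n$?''. Each costs $D^{\Oh(n)}$ by
Theorem~\ref{thm:exact}.

For normalized $f$ and $x\in\R^k$ define
$$
\rho(x):=\min_{y\in\M}\|x-y\|,\qquad
\omega(x):=\min_{y\in\M}\max\{\|x-y\|,\sigma(y)\}.
$$
Both are infinite if $\M$ is empty. Otherwise both are $1$-Lipschitz and
$\omega>0$.

The {\em dyadic cubes} of level $0$ are the $2^k$ closed cubes of side $2$
that tile $[-2,2]^k$. Halving all sides of a dyadic cube gives its $2^k$
{\em children}, which belong to the next level. We write $x_Q$ for the center
of a cube $Q$ and $\delta_Q$ for its diameter.

\begin{center}
\begin{minipage}{0.87\hsize}
\hrule\smallskip
{\bf Algorithm 1.} {\sf Pair}
\smallskip\hrule\smallskip
{\bf Input:} $f\in\Hd$\\
{\bf Preconditions:} $f$ is normalized and $\kappa(f)<\infty$
\smallskip\hrule\smallskip
put the cubes of level $0$ in a queue\\
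while the queue is not empty, remove a cube $Q$ from it\\
\hspace*{1cm}if $\omega(x_Q)\le10\,\delta_Q$ then split $Q$: add its children
to the queue\\
\hspace*{1cm}else declare $Q$ a leaf\\
$K_1:=$ the union of the leaves with $\rho(x_Q)\le\delta_Q/2$\\
$K_2:=$ the union of the leaves with $\rho(x_Q)\le3\,\delta_Q$
\smallskip\hrule\smallskip
{\bf Output:} $K_1,K_2$ and the list of visited cubes\\
{\bf Postconditions:} $\M\subset K_1\subset K_2\subset\R^k\setminus\{0\}$.
There is a retraction $\pi:K_2\to\M$ such that $\pi|_{K_1}$ is homotopic in
$K_2$ to the inclusion. The sets are invariant, and the maps equivariant,
under $x\mapsto-x$.
\smallskip\hrule
\end{minipage}
\end{center}

\begin{proposition}\label{prop:pair}
Algorithm {\sf Pair} halts and its output satisfies the postconditions. Its
cost, and the number of cubes it visits, are at most
$$D^{\Oh(n)}(1+\Lambda(f))\log(2+\kappa(f)).$$
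\end{proposition}

The count rests on the following lemma.

\begin{lemma}\label{lem:count}
Fix $c\ge1$. The number of dyadic cubes $Q$ with $\omega(x_Q)\le c\,\delta_Q$
is at most $D^{\Oh(n)}\Lambda(f)\log(2+\kappa(f))$.
\end{lemma}

\begin{proof}
By~\eqref{eq:sigma} we have $\omega\ge1/(8D^2\kappa(f))$, so such cubes occur
in only $\Oh(\log(nD(1+\kappa(f))))$ levels. Fix a level, with cubes of
diameter $\delta$. For each cube $Q$ to be counted there is $y\in\M$ with
$\|x_Q-y\|\le c\delta$ and $\sigma(y)\le c\delta$. By
Lemma~\ref{lem:local}(ii), the integral of $\sigma^{-r}$ over the part of $\M$
within $2c\delta$ of $x_Q$ is at least $2^{-r}n^{-r/2}$.

A cube of this level has volume $(\delta/\sqrt k)^k$, and a ball of radius
$(2c+1)\delta$ has volume at most $(C\delta/\sqrt k)^k$. Hence no point is
within $2c\delta$ of more than $C^k$ centers. The number of cubes counted in
this level is therefore at most
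$$
C^k2^rn^{r/2}\int_\M\sigma^{-r}\le C^k(16D^2)^r\Lambda(f).\qedhere
$$
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:pair}]
The condition $\omega(x_Q)\le10\,\delta_Q$ says that there are $y\in\R^k$ and
$v\in\R^m$ with
\begin{gather*}
\|f(y)\|^2+(\|y\|^2-1)^2+(\|v\|^2-1)^2=0,\\
\|y-x_Q\|^2\le100\,\delta_Q^2,\qquad\|Df(y)\tr v\|^2\le100\,\delta_Q^2 .
\end{gather*}
These are three conditions of degree at most $2D$ in at most $2n+1$ variables,
so the test costs $D^{\Oh(n)}$. The same holds for the tests on $\rho$. The
bounds now follow from Lemma~\ref{lem:count}.

If $\M$ is empty, then so are $K_1$ and $K_2$. Otherwise all cubes of level
$0$ are split. Every leaf $Q$ is then an unsplit child of a split cube, and
since $\omega$ is $1$-Lipschitz,
\begin{equation}\label{eq:leaf}
9\,\delta_Q\le\omega(x)\le21\,\delta_Q\qquad\text{for all }x\in Q.
\end{equation}
Note also that if $\rho(x)<\omega(x)$ and $y\in\M$ is nearest to $x$, then
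\begin{equation}\label{eq:near}
\omega(x)\le\sigma(y)\le\tfrac14 .
\end{equation}

Let $U:=\{x\in\R^k\mid9\rho(x)\le\omega(x)\}$. By~\eqref{eq:near} it lies in
$[-2,2]^k$, which the leaves cover. Clearly $\M\subset K_1$. On a leaf of
$K_1$ we have $\rho\le\delta_Q\le\omega/9$, so $K_1\subset U$. If a leaf meets
$U$, then $\rho(x_Q)\le(\frac{21}9+\frac12)\delta_Q<3\delta_Q$, so
$U\subset K_2$.

On a leaf of $K_2$ we have $\rho\le\frac72\delta_Q<\omega/2$.
By~\eqref{eq:near} and Lemma~\ref{lem:local}(i), each $x\in K_2$ has a unique
nearest point $\pi(x)$ in $\M$, at distance less than $\frac18$. Thus
$0\notin K_2$, and $\pi$ is a continuous retraction. For $x\in U$ and
$t\in[0,1]$, the point $x_t:=x+t(\pi(x)-x)$ satisfies
$$
9\rho(x_t)\le9(1-t)\rho(x)\le\omega(x)-t\rho(x)\le\omega(x_t).
$$
So $x_t\in U\subset K_2$, and this is the required homotopy. All these
constructions commute with $x\mapsto-x$.
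\end{proof}

\section{Computing the homology groups from the pair}\label{sec:homology}

\begin{lemma}\label{lem:cancel}
For every $j\ge0$, with integer coefficients and $H_{-1}=0$,
$$
H_j(K_2)\oplus H_{j-1}(K_1)\ \cong\
H_j(K_2,K_1)\oplus H_{j-1}(\M)\oplus H_j(\M).
$$
The same holds for the quotients $K_1/\pm$, $K_2/\pm$ and $\M_\IP$.
\end{lemma}

\begin{proof}
The retraction splits the singular chain complexes as
$C_*(K_i)=C_*(\M)\oplus E_i$, where $E_i$ is the kernel of $\pi_*$. The
inclusion $C_*(K_1)\to C_*(K_2)$ is chain homotopic to $\mathrm{id}\oplus0$,
and homotopic chain maps have isomorphic mapping cones. Hence
$H_j(K_2,K_1)\cong H_j(E_2)\oplus H_{j-1}(E_1)$. Add
$H_j(\M)\oplus H_{j-1}(\M)$ to both sides. By equivariance the same argument
applies to the quotients.
\end{proof}

\begin{proposition}\label{prop:cost}
The Betti numbers and torsion coefficients of $\M_\IS$ and $\M_\IP$ can be
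computed with cost
$$D^{\Oh(n)}\big((1+\Lambda(f))\log(2+\kappa(f))\big)^{3.4}.$$
\end{proposition}

\begin{proof}
We build a cell complex level by level. Start with the relatively open faces
of the cubes of level $0$. At each level, replace every face of a cube split
at that level by the faces of the next level that it contains. Each step
subdivides a subcomplex. We end with a regular cell decomposition of
$[-2,2]^k$ into open boxes, in which every visited cube is a subcomplex. The
number $S$ of cells is at most $3^k$ times the number of visited cubes.

Orient each cell by the order of the coordinates. A $(j-1)$-cell occurs in the
boundary of a $j$-cell exactly when it lies in one of its facets, and it then
has the usual sign of that facet. No cell of $K_2$ is its own opposite, since
cells are convex and $0\notin K_2$. The chain complexes of the quotients are
thus obtained by identifying each $j$-cell with $(-1)^j$ times its opposite.
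All boundary matrices of $K_1$, $K_2$, $(K_2,K_1)$ and their quotients have
bounded entries, and can be written down with cost $n^{\Oh(1)}S^2$. By
Theorem~\ref{thm:smith} we get their homology groups with cost
$\Oh(nS^{3.4})$.

Finitely generated abelian groups can be cancelled from direct sums, so
Lemma~\ref{lem:cancel} determines $H_j(\M)$ by induction on $j$. No factoring
into primes is needed for this. By Hadamard's inequality the torsion
coefficients found above have total bit size $\Oh(nS\log S)$. In time
quadratic in this size one finds pairwise coprime integers $b>1$ such that
each coefficient is a product of their powers~\cite{BDS}. Every group at hand
is then a sum of copies of $\Z$ and of groups $\Z/b^e$. Cancellation is
subtraction of multiplicities, and the torsion coefficients are recovered by
multiplying out. The projective case is the same. We conclude with
Proposition~\ref{prop:pair}.
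\end{proof}

Together with~\eqref{eq:Lambda}, this proves Theorem~\ref{thm:main}(i).

\section{On the expected cost for random systems}\label{sec:random}

\begin{theorem}\label{thm:moment}
Fix $p\in(3,\frac72)$. For $f$ uniform in $\IS^{N-1}$ we have
$\E\,\Lambda(f)^p\le D^{\Oh(n)}$.
\end{theorem}

\begin{proof}
By scale invariance we may take $f$ standard Gaussian for the Weyl norm. Write
$$
\Lambda(f)=\Big(\frac{\|f\|_\infty}{\sqrt n}\Big)^r\,Y,\qquad
Y:=n^r\int_\M\sigma^{-r}.
$$
We show that every moment of fixed order of the first factor is $D^{\Oh(n)}$,
and that $\E\,Y^p\le D^{\Oh(n)}$ for each fixed $p\in(3,\frac72)$. Since this
range of $p$ is open, H\"older's inequality then gives the theorem.

By Bernstein's inequality, $f$ is $D\|f\|_\infty$-Lipschitz for the angular
distance. Let $x$ run over a $\frac1{4D}$-net of $\IS^n$ and $v$ over a
$\frac12$-net of $\IS^{m-1}$. Then
$\|f\|_\infty\le3\max|\langle v,f(x)\rangle|$, a maximum over $D^{\Oh(n)}$
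standard Gaussian variables. So
$\E\|f\|_\infty^s\le D^{\Oh(n)}3^s(s+1)^{s/2}$. For $s=\Oh(n)$ this is
$D^{\Oh(n)}n^{s/2}$, which settles the first factor.

Now put $q:=p-1$, so that $a=2q-3<2$. H\"older's inequality on $\M$ gives
$$
\Big(\int_\M\sigma^{-r}\Big)^p\le
\Big(\int_\M J\Big)^{q}\int_\M\sigma^{-rp}J^{-q}.
$$
Proposition~\ref{prop:curv} bounds the first integral on the right for every
well-posed $f$. As $J=\sigma^{-r}\det(\sigma^2I+H^2)^{1/2}$, we obtain
\begin{equation}\label{eq:holder}
Y^p\le D^{\Oh(n)}\,n^{r+qr/2}\int_\M\varphi,\qquad
\varphi:=\sigma^{-r}\det(\sigma^2I+H^2)^{-q/2}.
\end{equation}
The Kac--Rice formula for weighted volumes (see~\cite[Ch.~6]{AW}; here it is
the coarea formula on the set of pairs $(f,x)$ with $f(x)=0$) states that
\begin{equation}\label{eq:rice}
\E\int_\M\varphi=(2\pi)^{-m/2}\int_{\IS^n}
\E\big[\Jac Df(x)\cdot\varphi(x)\ \big|\ f(x)=0\big]\,dx .
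\end{equation}
By orthogonal invariance it is enough to bound the integrand at
$x=(1,0,\dots,0)$. Write $X'=(X_1,\dots,X_n)$. Given that $f(x)=0$,
$$
f_i=\sqrt{d_i}\,X_0^{d_i-1}(BX')_i
+\tfrac12\sqrt{d_i(d_i-1)}\,X_0^{d_i-2}\langle X',G_iX'\rangle+\cdots,
$$
where $B$ is a standard Gaussian $m\times n$ matrix, the $G_i$ are
$n\times n$ GOE matrices, and all of these are independent. The number
$\sigma$, the vector $v$ and the space $T_x\M=\ker B$ depend only on $B$. So,
given $B$, the matrix $H$ is an $r\times r$ GOE matrix multiplied by
$(\sum v_i^2d_i(d_i-1))^{1/2}\ge1$. Moreover $\sigma\ge\sigma_m(B)$ and
$\Jac Df(x)\le D^{m/2}\Jac B$. By part~(ii) and then part~(i) of
Lemma~\ref{lem:matrices}, the integrand in~\eqref{eq:rice} is at most
$$
D^{\Oh(n)}n^{-qr/2}\,
\E\big[\Jac B\,(\sigma_m(B)^{-r}+\sigma_m(B)^{-r-a})\big]
\le D^{\Oh(n)}n^{-qr/2-r/2}\,\E\Jac B .
$$
Formula~\eqref{eq:rice} for $m$ linear forms and weight $1$ reads
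$(2\pi)^{-m/2}\vol(\IS^n)\,\E\Jac B=\vol(\IS^r)$, and
$\vol(\IS^r)\le C^nn^{-r/2}$. Hence
$\E\int_\M\varphi\le D^{\Oh(n)}n^{-r-qr/2}$. With~\eqref{eq:holder} this gives
$\E\,Y^p\le D^{\Oh(n)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii) and (iii)]
By Theorem~\ref{thm:moment} with $p=3.45$, the bound~\eqref{eq:logkappa} and
H\"older's inequality, we have for every fixed $c\ge1$
\begin{equation}\label{eq:mean}
\E\big[(1+\Lambda(f))^{3.4}\log^c(2+\kappa(f))\big]\le D^{\Oh(n)}.
\end{equation}
Part~(ii) follows from Proposition~\ref{prop:cost}. Part~(iii) follows from
Markov's inequality and $N\ge nD$.
\end{proof}

\section{Computing Betti numbers modulo 2 for arbitrary systems}
\label{sec:mod2}

In this section $f\in\Hd$ is arbitrary and homology has coefficients in
$\F_2$. Put $d:=4D+4$ and $\mu:=(d-1)^k$. Let $\A$ be the affine space of
complex polynomials
$$g=z_0^d+\cdots+z_n^d+(\text{terms of degree less than }d).$$
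We attach to each $g\in\A$ a filtration of one fixed vector space of dimension
$\mu$. We then show how to compute this filtration, and how to read real Betti
numbers from it.

\subsection{Thimbles and filtrations}

Each $g\in\A$ has $\mu$ critical points, counted with multiplicity. Uniformly
on compact subsets of $\A$,
\begin{equation}\label{eq:tame}
\|\nabla\Re g(z)\|\ge\mathrm{const}\cdot\|z\|^{d-1}
\qquad\text{for large }\|z\|.
\end{equation}
So Morse theory applies to $\Re g$. Call $t\in\R$ {\em regular} for $g$ if it
is not the real part of a critical value, and put
$X_t=X_t(g):=\{z\in\C^k\mid\Re g(z)\le t\}$. We write $-T$ for a number below
all levels and all real parts of critical values under consideration. Its
choice does not matter.

Suppose that the critical points of $g$ are nondegenerate. They all have index
$k$ for $\Re g$. Hence, for regular $t$, the group $H_*(X_t,X_{-T})$ is
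concentrated in degree $k$ and injects into $H_k(\C^k,X_{-T})$. Morse theory
also gives the following way to find a basis.
\begin{quote}
(M) For each critical point $a$ take an embedded $k$-disc with boundary in
$X_{-T}$ on which $\Re g$ attains its maximum only at $a$, nondegenerately.
Then the discs with $\Re g(a)<t$ form a basis of $H_k(X_t,X_{-T})$.
\end{quote}
The gradient flow of $\Re g$ preserves $\Im g$. So if the critical values have
$\mu$ distinct imaginary parts, no flow line joins two critical points. The
descending manifold $\Gamma_c$ of the critical point with value $c$ is then a
properly embedded copy of $\R^k$, which $g$ maps onto $c-[0,\infty)$. These
{\em thimbles}, truncated far out, are discs as in~(M).

Consider the $d$ rays in $\C$ on which $z^d$ is real and nonpositive. Let
$W\subset\F_2^d$ be the space of sums of an even number of them, and let
$V:=W^{\otimes k}$. An element of $V$ is an unbounded $k$-cycle in $\C^k$, made
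of products of rays, along which $\Re g\to-\infty$ for every $g\in\A$.
Truncation far out defines a linear map
$$j_g:V\to H_k(\C^k,X_{-T}(g)).$$
For regular $t$, let $F_t(g)\subset V$ be the preimage under $j_g$ of the image
of $H_k(X_t,X_{-T})$.

\begin{lemma}\label{lem:transport}
\begin{description}
\item[(i)] If $g_s$ is a smooth path in $\A$ and $t$ is regular for all $g_s$,
then $F_t(g_s)$ does not depend on $s$.
\item[(ii)] There is an explicit $g_0\in\A$ whose critical values have $\mu$
distinct imaginary parts, and for which vectors of $V$ representing the
thimbles can be computed with cost $D^{\Oh(n)}$.
\item[(iii)] The map $j_g$ is an isomorphism for every $g\in\A$.
\end{description}
\end{lemma}

\begin{proof}
(i) Let $s$ range over a compact interval and put $h_s:=\Re g_s$. Take a smooth
function $\beta$ on $\R$ that equals $1$ near $t$ and $-T$, and whose support
is compact and consists of numbers regular for all $g_s$. Since
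$\partial_sh_s$ has degree less than $d$, the vector field
$$-\beta(h_s)\,(\partial_sh_s)\,\nabla h_s/\|\nabla h_s\|^2$$
is bounded, by~\eqref{eq:tame}. Its flow is an isotopy of $\C^k$ that carries
the sets $X_t(g_s)$ to one another, and likewise the sets $X_{-T}(g_s)$. If a
relative cycle of $(\C^k,X_{-T}(g_s))$ varies continuously with $s$, then
pulling it back by the isotopy gives a homotopy. So its classes correspond to
one another under the isotopy. This applies to an element of $V$ truncated far
enough out. Thus the isotopy commutes with the maps $j_{g_s}$, which
proves~(i).

(ii) Let $p(z):=z^d-dz$ and $g_0:=\sum_{j=0}^n2^{jd}p(z_j/2^j)$. The critical
values of $g_0$ are $-(d-1)\sum_j2^{jd}\zeta_j$, with $\zeta_j^{d-1}=1$. As
$d-1$ is odd, the imaginary parts of two different such roots of unity differ
by at least $4/(d-1)^2$. This exceeds $2/(2^d-1)$, so the $\mu$ sums have
distinct imaginary parts.

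The thimble of $p$ at $\zeta$ is the component through $\zeta$ of the plane
curve $\{\Im p=\Im p(\zeta),\ \Re p\le\Re p(\zeta)\}$. Each of its two ends
has the direction of one of the $d$ rays. Let $w_\zeta\in W$ be the sum of
these two rays; it is found by Theorem~\ref{thm:exact}(ii). The curve can be
deformed onto the two rays while $\Re p$ stays bounded above and tends to
$-\infty$ at the ends. The thimbles of $g_0$ are products of rescaled copies
of these curves, so their classes are
$j_{g_0}(w_{\zeta_0}\otimes\cdots\otimes w_{\zeta_n})$.

(iii) By~(ii) and~(M), $j_{g_0}$ maps onto a space of dimension $\mu=\dim V$.
The isotopy in~(i), taken for the level $-T$ alone, extends this to all $g$.
\end{proof}

Call $g$ {\em separated} if its critical values have $\mu$ distinct real
parts. The spaces $F_t(g)$ then form a complete flag in $V$, the {\em flag of
$g$}. By Lemma~\ref{lem:transport}(i) it is constant along paths of separated
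polynomials. To get past a polynomial that is not separated we rotate it. For
$\phi\in\R$ let
$$g^\phi(z):=e^{-i\phi}g(e^{i\phi/d}z)\in\A .$$
Its critical values are those of $g$ multiplied by $e^{-i\phi}$. Multiplication
by $e^{-2\pi i/d}$ permutes the rays and so acts on $V$. Since
$g^{\phi+2\pi}(z)=g^\phi(e^{2\pi i/d}z)$,
\begin{equation}\label{eq:period}
F_t(g^{\phi+2\pi})=e^{-2\pi i/d}\cdot F_t(g^\phi).
\end{equation}

\begin{lemma}\label{lem:rotate}
If $g^\phi$ is separated, then $V$ has a basis $(\gamma_c)$, indexed by the
critical values of $g$, such that
$$F_t(g^\psi)=\operatorname{span}\{\gamma_c\mid\Re(e^{-i\psi}c)<t\}$$
for all $\psi\in[\phi,\phi+\pi]$ and all $t$ regular for $g^\psi$. When
$\phi=-\pi/2$ the $\gamma_c$ represent the thimbles of $g$.
\end{lemma}

\begin{proof}
Replacing $g$ by $g^{\phi+\pi/2}$, we may assume $\phi=-\pi/2$. The critical
values of $g$ then have distinct imaginary parts. Let
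$\gamma_c:=j_g^{-1}[\Gamma_c]$. On $e^{-i\psi/d}\Gamma_c$ we have
$$\Re g^\psi=\Re(e^{-i\psi}c)-u\cos\psi,$$
where $u\ge0$ is the value of $c-g$ at the corresponding point of $\Gamma_c$.
So for $|\psi|<\pi/2$ these rotated thimbles satisfy~(M) for $g^\psi$. They
vary continuously with $\psi$, so by the proof of
Lemma~\ref{lem:transport}(i) they are represented by the same vectors
$\gamma_c$. This proves the formula for $|\psi|<\pi/2$. If $t$ is regular at
$\psi=\pm\pi/2$, it is regular for nearby $\psi$, and
Lemma~\ref{lem:transport}(i) extends the formula to the endpoints.
\end{proof}

\begin{remark}\label{rem:rotate}
Suppose that $g^\phi$ is separated and that we know the flags of $g^\phi$ and
$g^{\phi+\pi}$. If $\Re(e^{-i\phi}c)$ is the $j$th smallest of these real
parts, then $\gamma_c$ spans the intersection of the $j$-dimensional member of
the first flag with the $(\mu-j+1)$-dimensional member of the second. So
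linear algebra over $\F_2$ gives all $F_t(g^\psi)$ for
$\psi\in[\phi,\phi+\pi]$. By~\eqref{eq:period} we know the flag of
$g^{\phi+l\pi}$ for every integer $l$, so the same holds for all $\psi$. The
only other data needed are comparisons among the real parts of rotated critical
values and $t$.
\end{remark}

\subsection{Computing the filtration}

Let $g_s$ be a line in $\A$, with affine parameter $s$. The partial
derivatives of $g_s$ have leading terms $dz_j^{d-1}$. They therefore form a
Gr\"obner basis, and the quotient algebra has as a basis the $\mu$ monomials
with all exponents below $d-1$. Reduce the $D^{\Oh(n)}$ monomials of degree at
most $(k+1)d$ in order of increasing degree. This gives the matrix of
multiplication by $g_s$, whose entries have degree $\Oh(kd)$ in $s$. Its
characteristic polynomial $\chi(s,c)$ has as roots the critical values of
$g_s$, with multiplicities~\cite[Ch.~4]{BPR}. It has degree $D^{\Oh(n)}$ and is
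computed with cost $D^{\Oh(n)}$.

From here on, our questions about critical values are questions about $\chi$
in a bounded number of real variables. Theorem~\ref{thm:exact}(ii) answers
each with cost $D^{\Oh(n)}$. The real numbers involved are sample points,
given as roots of polynomials of degree $D^{\Oh(n)}$.

\begin{proposition}\label{prop:filtration}
Given $g\in\A$ and a number $t$ regular for $g$, one can compute
$F_t(g)\subset V$ with cost $D^{\Oh(n)}$.
\end{proposition}

\begin{proof}
Let $g_s:=(1-s)g_0+sg$, for $s\in\C$. The discriminant of $\chi$ with respect
to $c$ does not vanish at $s=0$, so it has at most $D^{\Oh(n)}$ roots. The arcs
$s(x)=x+ijx(1-x)$, $0<x<1$, for $j=0,1,2,\dots$, are pairwise disjoint. We can
thus find one that contains no root. Write $g_{[x]}:=g_{s(x)}$. For
$0\le x<1$ this polynomial has $\mu$ distinct critical values.

Let $\Phi:=\{\arctan j\mid j=0,\dots,\mu^2\}$. For $\phi=\arctan j$, the number
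$\Re(e^{-i\phi}c)$ is a fixed positive multiple of $\Re c+j\Im c$. Two
distinct values of $c$ give the same number for at most one $j$. So the sets
$$\{x\in[0,1)\mid g_{[x]}^\phi\text{ is separated}\},\qquad\phi\in\Phi,$$
cover $[0,1)$. They are relatively open, and each is a computable union of at
most $D^{\Oh(n)}$ intervals. Hence we can compute points
$0=x_0<\dots<x_l<1$, with $l\le D^{\Oh(n)}$, and angles
$\phi_0,\dots,\phi_l\in\Phi$, such that $g_{[x]}^{\phi_j}$ is separated on
$[x_j,x_{j+1}]$ if $j<l$, and on $[x_l,1)$ if $j=l$.

On the $j$th of these intervals the flags for the angles $\phi_j$ and
$\phi_j+\pi$ are constant. At $x_0$ we know the flags for the angles
$\pm\pi/2$, by Lemmas~\ref{lem:transport}(ii) and~\ref{lem:rotate}. At each
$x_j$ in turn, Remark~\ref{rem:rotate} converts the pair of flags we have into
the pair for $\phi_j$ and $\phi_j+\pi$.

Finally choose $x\in[x_l,1)$ such that $t$ is regular for $g_{[x']}$ whenever
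$x\le x'\le1$. Then $F_t(g)=F_t(g_{[x]})$, and one more use of
Remark~\ref{rem:rotate} gives this space. There are $D^{\Oh(n)}$ steps, each of
cost $D^{\Oh(n)}$.
\end{proof}

\subsection{From the filtration to the real set}

If $g\in\A$ is even, then the origin is a critical point and the other
critical points come in opposite pairs. So $g$ has at most $(\mu+1)/2$ critical
values. Call $g$ {\em good} if it has that many. Its critical points are then
nondegenerate, and two of them have the same value only if they are opposite.
On a line of even polynomials, goodness is the nonvanishing of one principal
subresultant coefficient of $\chi$ and $\partial\chi/\partial c$. This is a
polynomial of degree $D^{\Oh(n)}$ in the parameter.

For real $g$ put $S_t:=\{x\in\R^k\mid g(x)\le t\}$, a compact set.

\begin{lemma}\label{lem:thicken}
With cost $D^{\Oh(n)}$ one can compute a real, even, good $g\in\A$ and a number
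$R$, not a critical value of $g$, with the following properties: $g>R$ on
$i\R^k$, and $S_R$ and $S_R/\pm$ have the same Betti numbers modulo~$2$ as
$\M_\IS$ and $\M_\IP$, respectively.
\end{lemma}

\begin{proof}
Let $q$ be the even polynomial with $q(0)=0$ and $q'(z)=d\prod(z-j)$, the
product being over the integers with $|j|<d/2$. Let $\ell(z):=\sum_jd^jz_j$.
The critical points $a$ of $\sum_jq(z_j)$ are nondegenerate and form a grid on
which $\ell$ is injective. Adding $\varepsilon\ell^2$ changes the critical
value at $a$ by $\varepsilon\ell(a)^2+\Oh(\varepsilon^2)$. So
$g_*:=\sum_jq(z_j)+\varepsilon\ell^2$ is good for small $\varepsilon\ne0$, and
hence for all but $D^{\Oh(n)}$ values of $\varepsilon$. We find a positive
integer value by trial.

Choose an integer $R$ that is not a critical value of $g_*$ and exceeds the sum
of the absolute values of its coefficients. Then $g_*<R$ on $\IS^n$. Let
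$$P:=f_1^4+\dots+f_m^4+(z_0^2+\dots+z_n^2-1)^2 .$$
This polynomial is even and has degree less than $d$. On $\R^k$ it is
nonnegative, with zero set $\M_\IS$, and on $i\R^k$ it is at least $1$. On the
line $g_*+\lambda P$, neither $\chi(\lambda,R)$ nor the subresultant
coefficient above vanishes at $\lambda=0$. By Cauchy's bound we compute
$\lambda_0>0$ larger than all their real roots. Put $g:=g_*+\lambda_0P$.

Since $4$ divides $d$, the real polynomial $y\mapsto(g_*+\lambda P)(iy)$ has
leading form $\sum y_j^d$. Its minimum is a critical value of $g_*+\lambda P$,
is continuous in $\lambda$, and tends to $+\infty$ with $\lambda$. It never
equals $R$ for $\lambda\ge\lambda_0$, so it exceeds $R$ at $\lambda_0$.

The compact sets $\{x\in\R^k\mid g_*+\lambda P\le R\}$, for
$\lambda\ge\lambda_0$, decrease to $\M_\IS$. As $R$ is never a critical value,
they are carried to one another by an isotopy commuting with $x\mapsto-x$.
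They are nested, so the inclusions between them are equivariant homotopy
equivalences. By continuity of \v Cech cohomology, $S_R$ has the cohomology of
$\M_\IS$, and $S_R/\pm$ has that of $\M_\IP$.
\end{proof}

The last ingredient is a classical consequence of Smith theory.

\begin{lemma}\label{lem:smiththeory}
Let $(X,A)$ be a finite-dimensional $\Z/2$-CW pair, with involution $\mathsf c$
and no fixed point in $A$. If $E:=H_*(X,A)$ is finite-dimensional and
concentrated in one degree, then the fixed set satisfies
$$\dim H_*(X^{\mathsf c})=\dim E-2\rank\big((1+\mathsf c)|_E\big).$$
\end{lemma}

\begin{proof}
In degrees above $\dim X$, the equivariant cohomology of $(X,A)$ is that of the
fixed set~\cite[\S VII.1]{Bre}. In each such degree its dimension is therefore
$\dim H_*(X^{\mathsf c})$. The spectral sequence of the Borel fibration has a
single nonzero row. So in high degree the same group is
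$\ker(1+\mathsf c)/\operatorname{im}(1+\mathsf c)$, taken on the dual of $E$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mod2}]
Take $g$ and $R$ from Lemma~\ref{lem:thicken}. Complex conjugation $\mathsf c$
and the map $\iota:z\mapsto-z$ permute the rays, and so act on $V$ by explicit
matrices. They preserve the sets $X_t(g)$ and commute with $j_g$.

Let $t\le R$ be regular. The fixed set of $\mathsf c$ in $X_t$ is $S_t$, and
$S_{-T}$ is empty. Also $H_*(X_t,X_{-T})$ is concentrated in degree $k$, where
it equals $F_t(g)$. So Proposition~\ref{prop:filtration} and
Lemma~\ref{lem:smiththeory} give $\dim H_*(S_t)$.

The set $X_t$ does not meet $i\R^k$. Hence $\iota$ acts freely on it, and the
fixed set of $\mathsf c$ in $X_t/\pm$ is exactly $S_t/\pm$. By Morse theory on
the quotient, $X_t$ arises from $X_{-T}$, up to $\iota$-equivariant homotopy,
by attaching pairs of opposite $k$-cells. So $H_*(X_t/\pm,X_{-T}/\pm)$ is
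concentrated in degree $k$, and the projection identifies it with
$F_t(g)/(1+\iota)F_t(g)$, compatibly with $\mathsf c$.
Lemma~\ref{lem:smiththeory} now gives $\dim H_*(S_t/\pm)$.

It remains to separate the degrees. List the real critical points of $g$ by
applying Theorem~\ref{thm:exact}(i) to $\|\nabla g\|^2=0$. Find their Morse
indices by Descartes' rule, from the signs of the coefficients of the
characteristic polynomial of the Hessian; these are univariate sign
computations. Let $c_1<\dots<c_l$ be the critical values of $g|_{\R^k}$ below
$R$. If there are none, then $S_R$ is empty. Otherwise compute the two total
Betti numbers at a regular $t$ in each of the intervals
$(c_1,c_2),\dots,(c_l,R)$. Below $c_1$ the set $S_t$ is empty.

Since $g$ is good and $g(0)>R$, each $c_i$ is attained at exactly one pair of
opposite critical points, of index $j$ say. When $t$ passes $c_i$, we attach
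$e=2$ cells of dimension $j$ to $S_t$, and $e=1$ such cell to $S_t/\pm$. If the
total Betti number changes by $\eta$, then the exact sequence of the pair shows
that $b_j$ increases by $(e+\eta)/2$, that $b_{j-1}$ decreases by $(e-\eta)/2$,
and that the others are unchanged. After $l\le\mu$ steps we have all Betti
numbers modulo~$2$ of $S_R$ and $S_R/\pm$. The total cost is $D^{\Oh(n)}$.

The calls to algebraic subroutines are nested to bounded depth, and the data
updated from step to step along the path are matrices over $\F_2$. So for
integer input all numbers have bit size $\tau^{\Oh(1)}D^{\Oh(n)}$, which gives
the bound on bit operations.
\end{proof}

\section{Postponed proofs}\label{sec:proofs}

\subsection{Proof of Lemma~\ref{lem:bernstein}}

Bernstein's inequality states that $\max\|u'\|\le D\max\|u\|$ for a
trigonometric polynomial $u$ of degree at most $D$ with values in a normed
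space. On great circles it bounds the tangential derivative of $f$ by
$D\|f\|_\infty$. Euler's formula gives the same bound for the radial
derivative. This proves the first inequality. The second follows on applying
Bernstein's inequality to $Df$, since angular distance is at most $\pi/2$ times
Euclidean distance.

For the third, write $z=y\cos\theta+w\sin\theta$, with $w\perp y$ a unit vector
and $0\le\theta\le\pi$. As $Df(y)y=0$, the vector to be bounded is
$$u(\theta):=f(y\cos\theta+w\sin\theta)-\sin\theta\,Df(y)w.$$
We have $u(0)=u'(0)=0$ and
$\|u''\|\le(D^2+D)\|f\|_\infty\le\frac32D^2\|f\|_\infty$. Hence
$\|u(\theta)\|\le\frac{3\pi^2}{16}D^2\|f\|_\infty\|z-y\|^2$, and
$3\pi^2/16<2$.\qed

\subsection{Proof of Lemma~\ref{lem:local}}

Write $\sigma=\sigma(y)$ and $L:=(\ker Df(y))^\perp$, so that
$\R^k=\R y\oplus T_y\M\oplus L$ orthogonally. By Lemma~\ref{lem:bernstein},
\begin{equation}\label{eq:taylor}
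\|f(z)-Df(y)z\|\le\tfrac12\|z-y\|^2\qquad\text{for }z\in\IS^n.
\end{equation}

(i) We have $x-y=by+u$ with $b\in\R$ and $u\in L$. Let $z\in\M$, $z\ne y$. Then
$\langle y,z-y\rangle=-\frac12\|z-y\|^2$, and~\eqref{eq:taylor} gives
$|\langle u,z-y\rangle|\le\|u\|\,\|z-y\|^2/(2\sigma)$. As $\sigma\le1$,
$$
2\langle x-y,z-y\rangle\le\Big(|b|+\frac{\|u\|}\sigma\Big)\|z-y\|^2
\le\frac{2\|x-y\|}{\sigma}\|z-y\|^2<\|z-y\|^2 .
$$
This says that $\|x-z\|>\|x-y\|$.

(ii) Fix $w\in T_y\M$ with $\|w\|\le\sigma/2$. For $u\in L$ with
$\|u\|\le\sigma/2$ put
$$z(u):=(1-\|w+u\|^2)^{1/2}\,y+w+u\in\IS^n.$$
Then $\|z(u)-y\|^2\le2\|w+u\|^2\le\sigma^2$. Let $\dagger$ denote the
Moore--Penrose inverse. By~\eqref{eq:taylor}, the map
$$
u\mapsto u-Df(y)^\dagger f(z(u))=-Df(y)^\dagger\big(f(z(u))-Df(y)z(u)\big)
$$
sends the ball of radius $\sigma/2$ in $L$ to itself. By Brouwer's theorem it
has a fixed point, and there $f(z(u))=0$.

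So the orthogonal projection of $\{z\in\M\mid\|z-y\|\le\sigma\}$ to $T_y\M$
contains the ball of radius $\sigma/2$, and hence a cube of side
$\sigma/\sqrt n$. The set therefore has volume at least $\sigma^rn^{-r/2}$. On
it $\sigma(z)\le2\sigma$, and the claim follows.\qed

\subsection{Proof of Proposition~\ref{prop:curv}}

A vector normal to $\M$ in $\R^k$ at $x$ has the form $\nu=b_0x+Df(x)\tr b$ for
a unique $(b_0,b)\in\R\times\R^m$. The map $(x,\nu)\mapsto\nu$ from the normal
bundle to $\R^k$ has Jacobian $|p_x(\nu)|$, where
$$
p_x(\nu):=\det\Big(\big(b_0I+\textstyle\sum_ib_iD^2f_i(x)\big)\big|_{T_x\M}\Big)
$$
is a form of degree $r$ in $\nu$. The preimages of a regular value $\xi$ are
nondegenerate solutions of the square system
$$f(x)=0,\qquad\|x\|^2=1,\qquad b_0x+Df(x)\tr b=\xi .$$
By B\'ezout's theorem there are at most $D^{2n+2}$ of them. The area formula,
applied to the standard Gaussian density of $\R^k$, gives
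\begin{equation}\label{eq:area}
(2\pi)^{-r/2}\int_\M\E_\nu|p_x(\nu)|\,dx\le D^{2n+2},
\end{equation}
where $\nu$ is standard Gaussian in the normal space at $x$.

Fix $x$. The vector $u:=Df(x)\tr v/\sigma(x)$ is a unit normal orthogonal to
$x$. If $\lambda_1,\dots,\lambda_r$ are the eigenvalues of $H(x)/\sigma(x)$,
then
$$p_x(x\cos\theta+u\sin\theta)=\prod_j(\cos\theta+\lambda_j\sin\theta).$$
The coefficient of $e^{ir\theta}$ here has modulus $2^{-r}J(x)$. So some unit
normal $w$ satisfies $|p_x(w)|\ge2^{-r}J(x)$.

Write $\nu=tw+\nu'$ with $\nu'\perp w$. For fixed $\nu'$ we have
$p_x(\nu)=p_x(w)\prod_{j=1}^r(t-t_j)$ for some $t_j\in\C$. The mean of
$\log|t-t_j|$ over $[-\sqrt n,\sqrt n]$ is at least $\log\sqrt n-1$. By
Jensen's inequality, the mean of $\prod|t-t_j|$ over this interval is at least
$(\sqrt n/e)^r$. The Gaussian density on the interval is at least $C^{-n}$.
Hence $\E_\nu|p_x(\nu)|\ge C^{-n}n^{r/2}J(x)$, and~\eqref{eq:area} finishes the
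proof.\qed

\subsection{Proof of Lemma~\ref{lem:matrices}}

In both parts we use that, for $x\ge0$,
\begin{equation}\label{eq:gamma}
\Gamma(1+x)\ge\int_n^\infty u^xe^{-u}du\ge n^xe^{-n}.
\end{equation}

(i) The number $e_s:=\E[\Jac B\cdot\|B^\dagger v\|^s]$ is the same for all unit
vectors $v\in\R^m$. Take for $v$ the last coordinate vector. Then
$\|B^\dagger v\|=1/\xi$, where $\xi$ is the distance from the last row of $B$
to the span of the others. Also $\Jac B=\xi\Jac B'$, where $B'$ consists of
those other rows. The variable $\xi$ is independent of $B'$ and has the chi
distribution with $r+1$ degrees of freedom. As $s<r+2$,
$$
\frac{e_s}{\E\Jac B}=\frac{\E\,\xi^{1-s}}{\E\,\xi}
=2^{-s/2}\,\frac{\Gamma(\frac{r+2-s}2)}{\Gamma(1+\frac r2)}\le C^nn^{-r/2}.
$$
Now let $v_0$ be a left singular vector of $B$ for $\sigma_m(B)$. We have
$\|B^\dagger v\|\ge|\langle v,v_0\rangle|/\sigma_m(B)$, and
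$|\langle v,v_0\rangle|\ge\frac12$ for a proportion at least $C^{-m}$ of the
unit vectors $v$. Averaging over $v$ gives
$\E[\Jac B\cdot\sigma_m(B)^{-s}]\le C^m2^se_s$.

(ii) By monotonicity we may assume $t\le1$. The eigenvalues of $G$ have joint
density $Z_r^{-1}\prod_{i<j}|\lambda_i-\lambda_j|\,e^{-\sum\lambda_i^2/4}$,
where~\cite[Ch.~17]{Meh}
$$
Z_r=2^{r(r+1)/4}(2\pi)^{r/2}\prod_{j=1}^r\frac{\Gamma(1+j/2)}{\Gamma(3/2)} .
$$
Suppose $r\ge3$. By~\eqref{eq:gamma}, $Z_{r-3}/Z_r\le C^nn^{-3r/2}$. At the
price of a factor $r^3$ we may integrate only over the region where
$|\lambda_1|\le|\lambda_2|\le|\lambda_3|\le|\lambda_j|$ for all $j\ge4$. There
$|\lambda_i-\lambda_j|\le2|\lambda_j|$ whenever $i\le3$ and $i<j$. For $j\ge4$
we also use $(t^2+\lambda_j^2)^{-q/2}\le|\lambda_j|^{-q}$. Extending the
integral back to $\R^r$, we bound the expectation by
$$
r^38^r\,\frac{Z_{r-3}}{Z_r}\;\E|\det G'|^{3-q}\;
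\prod_{i=0}^2\int_\R
\frac{|\lambda|^ie^{-\lambda^2/4}}{(t^2+\lambda^2)^{q/2}}\,d\lambda,
$$
where $G'$ is a GOE matrix of size $r':=r-3$. Since $2<q<3$, the three
integrals are $\Oh(t^{1-q})$, $\Oh(t^{2-q})$ and $\Oh(1)$. Their product is
$\Oh(t^{-a})$.

For $r'\ge1$ we have $(\det G')^2\le(\operatorname{tr}(G'^2)/r')^{r'}$, and
$\operatorname{tr}(G'^2)$ is twice a chi-square variable with $r'(r'+1)/2$
degrees of freedom. So $\E(\det G')^2\le(r'+5)^{r'}$, and
$\E|\det G'|^{3-q}\le C^nn^{(3-q)r/2}$. Multiplying these bounds gives
$C^nn^{-qr/2}t^{-a}$.

For $r\le2$ only the first $r$ of the three integrals occur. Their product is
again $\Oh(t^{-a})$, and $n^{qr/2}\le C^n$.\qed

\section{On finite precision}\label{sec:precision}

Since the output is discrete, stability is measured, as in~\cite[\S7]{CKS}, by
the finest precision needed to guarantee a correct answer. In our version the
only rounding is that of the input. Everything after it is done in exact
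integer arithmetic, and we count its bit operations.

Let $\|f\|=1$ and $t=2^{-b}$ with $b\ge1$. Round the coefficients of $f$ to
$2b+\Oh(1)$ significant bits, and replace by $0$ those of absolute value below
$t^2/(2N)$. This gives a system $\tilde f$ with $\|\tilde f-f\|\le t^2$, whose
coefficients are dyadic numbers of bit size $\Oh(b)+D^{\Oh(n)}$. For
$h\in\Hd$ put
$$\eta(h):=\min_{x\in\IS^n}\max\{\|h(x)\|,\sigma_m(Dh(x))\}.$$
The variable-precision algorithm tries $b=1,2,\dots$ until
$\eta(\tilde f)>6Dt$. This is tested by Theorem~\ref{thm:exact}(i), as in
Section~\ref{sec:pair}. It then runs the algorithm of
Proposition~\ref{prop:cost} on $\tilde f$.

\begin{proposition}\label{prop:precision}
This procedure returns the homology groups of the zero sets of $f$. It stops
with $2^b=\Oh(D(1+\kappa(f)))$, and its number of bit operations is at most
$$D^{\Oh(n)}(1+\Lambda(f))^{3.4}\log^{\Oh(1)}(2+\kappa(f)).$$
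\end{proposition}

\begin{proof}
By Lemma~\ref{lem:bernstein}, $\eta$ is $2D$-Lipschitz for the Weyl norm. Also
$\eta(f)\ge1/(\sqrt2\,\kappa(f))$. So the test succeeds once $7Dt<\eta(f)$,
which bounds $b$.

Suppose it succeeds. All systems $f_s:=f+s(\tilde f-f)$, $0\le s\le1$, satisfy
$\eta(f_s)>5Dt$. The flow of $\dot y=-Df_s(y)^\dagger(\tilde f-f)(y)$ carries
their zero sets in $\IS^n$ to one another, and commutes with $y\mapsto-y$. So
the output is correct.

This flow takes $y\in\M$ to a zero $\tilde y$ of $\tilde f$ with
$\|y-\tilde y\|\le t/(5D)$. Put $\tilde\sigma:=\sigma_m(D\tilde f(\tilde y))$,
which exceeds $6Dt$. By Lemma~\ref{lem:bernstein},
$$
\|y-\tilde y\|\le\frac{\tilde\sigma}{30D^2},\qquad
\sigma(y)\le\tilde\sigma+2Dt^2+4D^2\frac t{5D}\le2\tilde\sigma .
$$
Moreover $\|\tilde f\|_\infty\ge\eta(\tilde f)/(2D)>3t$. So $\|f\|_\infty$ and
$\|\tilde f\|_\infty$ agree within a factor $2$, and both are at most $2$. It
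follows that, after both systems are normalized, the function $\omega$ of $f$
is at most a constant times that of $\tilde f$.

Every cube split in the run on $\tilde f$ is therefore among those counted by
Lemma~\ref{lem:count} for $f$, with an absolute constant $c$. The tests involve
numbers of bit size $D^{\Oh(n)}\log(2+\kappa(f))$, and the Smith forms were
already counted in bit operations. The proof of Proposition~\ref{prop:cost} now
gives the stated bound.
\end{proof}

Together with~\eqref{eq:Lambda} and~\eqref{eq:mean}, this proves
Theorem~\ref{thm:main}(iv).

\end{document}
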